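\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Lk}{\mathcal{L}}

\begin{document}

\title{Reversing pairs of bases in representable matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Conjectures of Gabow and of White both predict that a pair $(A,B)$ of bases of a matroid can be transformed into $(B,A)$ by symmetric exchanges of single elements. We prove this for every matroid that is representable over a field, with no restriction on the characteristic. In particular it holds for all binary matroids. More generally, for any subset of $A$, some multiple exchange of that subset is a composition of single exchanges. It follows that the ordered and the unordered forms of White's exchange property are equivalent for each representable matroid. The proof rests on a refinement of the Cauchy--Binet formula: if $XY^{t}=0$, then the expansion of $\det(XY^t)$ sums to zero separately on each connected component of the graph of common bases of $X$ and $Y$.
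\end{abstract}

\section{Introduction}

Let $M$ be a matroid on a finite set $E$. We write $S+e$ for $S\cup\{e\}$ and $S-e$ for $S\setminus\{e\}$. Let $(A,B)$ be an ordered pair of bases of $M$, and let $a\in A\setminus B$ and $b\in B\setminus A$. If $A-a+b$ and $B-b+a$ are both bases, the replacement
\begin{equation}\label{move}
(A,B)\longmapsto (A-a+b,\;B-b+a)
\end{equation}
is called a \textit{symmetric exchange}. By a theorem of Brualdi \cite{Br}, a suitable $b$ exists for every $a$. We write $(A,B)\sim(A',B')$ if the second pair is obtained from the first by finitely many symmetric exchanges. This is an equivalence relation. We call $(A,B)$ \textit{reversible} if $(A,B)\sim(B,A)$.

The matroid $M$ is \textit{representable} if, over some field, it is the matroid of linear independence of a family of vectors. In this case reversibility is a question of linear algebra. One is given two bases of a vector space and wishes to interchange them by trading one vector at a time, so that both sets are bases at every stage.

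\subsection{Motivation}

In 1976 Gabow \cite{Ga} asked whether every pair $(A,B)$ can be reversed with exactly $|A\setminus B|$ symmetric exchanges. In 1980 White \cite{Wh} conjectured that any two sequences of bases with the same multiset union are connected by symmetric exchanges. Reversibility of all pairs is a common consequence of these two statements. It is known for graphic and cographic matroids \cite{FRS}, transversal matroids \cite{Fa}, sparse paving matroids \cite{Bo} and split matroids \cite{BS}. The result closest to ours is due to B\'erczi, M\'atrav\"olgyi and Schwarcz, whose proof uses Seymour's decomposition theorem.

\begin{thm}[\cite{BMS}]\label{regular}
In a regular matroid of rank $r$, every pair of bases can be reversed with at most $r$ symmetric exchanges.
\end{thm}

Regular matroids are those representable over all fields at once. For matroids representable over one given field, a general connectivity theorem is not to be expected, since Larson \cite{La} has recently announced a binary counterexample to White's conjecture.

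Exchanges of several elements in a single step are much better understood. The following is the multiple exchange theorem of Greene, Brylawski and Woodall.

\begin{thm}[\cite{Gr,Bry,Wo}]\label{greene}
Let $A,B$ be bases of a matroid. For every $Z\subseteq A\setminus B$ there is $Z'\subseteq B\setminus A$ such that $(A\setminus Z)\cup Z'$ and $(B\setminus Z')\cup Z$ are bases.
\end{thm}

This theorem does not say that the new pair is equivalent to $(A,B)$. Kotlar and Ziv \cite{KZ} asked whether $Z'$ can be chosen so that the new pair is reached with $|Z|$ symmetric exchanges, and they proved that it can when $|Z|=2$.

\subsection{Results}

Our first main result settles the reversibility problem for representable matroids.

\begin{thm}\label{A}
Let $M$ be a matroid representable over a field of arbitrary characteristic. Then $(A,B)\sim(B,A)$ for all bases $A,B$ of $M$.
\end{thm}

This is the case $Z=A\setminus B$ of the following strengthening of Theorem \ref{greene}.

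\begin{thm}\label{B}
Let $A,B$ be bases of a representable matroid. For every $Z\subseteq A\setminus B$ there is $Z'\subseteq B\setminus A$ such that
\[(A,B)\sim\big((A\setminus Z)\cup Z',\;(B\setminus Z')\cup Z\big).\]
The exchanges can be chosen so that no element of $A\setminus Z$ is ever moved.
\end{thm}

White considered two forms of his property, according to whether or not the bases in a sequence may be permuted. The question of their equivalence is discussed by Laso\'n and Micha\l ek \cite{LM}. Theorem \ref{A} shows that they are equivalent for each representable matroid (Corollary \ref{TE}). It also gives, over every field, a weighted form of the equitability theorem of Akrami et al.\ \cite{Ak} and a fair division theorem for two agents (Section 5).

We stress two limitations. We obtain no useful bound on the number of exchanges, so we do not answer the questions of Gabow and of Kotlar and Ziv in their original form. Also, the method does not apply to matroids that are not representable.

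Our approach is via determinantal identities. For representable matroids, Theorem \ref{greene} follows from Sylvester's identity, that is, from the Pl\"ucker relations in which several vectors are exchanged \cite[8.1]{F}. Oki and Schwarcz \cite{OS} have derived further exchange properties from identities of this kind in characteristic zero. We show that Sylvester's identity remains true when only the terms in one equivalence class of $\sim$ are kept. This is evident for the relations that exchange one vector, since the nonzero terms of such a relation all lie in one class. In characteristic zero these relations are known to imply the others \cite[7.4]{F}. In positive characteristic they do not, and the proof has to use that each term is a product of two determinants. This is done in Theorem \ref{main}, which is our second main result.

Section 2 sets up the notation. In Section 3 we prove the determinantal identity. In Section 4 we deduce Theorems \ref{A} and \ref{B} and treat sequences of bases. Section 5 contains the applications to balanced partitions.

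\section{Preliminaries}

Let $K$ be a field and $E$ a finite set. Let $V$ and $W$ be $K$-vector spaces of the same dimension $k\ge1$. On each of them we fix a nonzero alternating $k$-linear form, and we denote both forms by square brackets. A \textit{pair of rank $k$} on $E$ consists of two families $x=(x_e)_{e\in E}$ in $V$ and $y=(y_e)_{e\in E}$ in $W$.

For $T\subseteq E$, let $x_T$ and $y_T$ be the lists of the vectors $x_t$ and $y_t$, $t\in T$, both taken in the same order. We say that $T$ is \textit{$y$-independent}, or a \textit{$y$-basis}, if $y_T$ is linearly independent, or a basis of $W$. We use the same terms for $x$. The \textit{weight} of a $k$-subset $S$ of $E$ is
\[w(S)=[x_S][y_S].\]
It does not depend on the order chosen for $S$. We call $S$ a \textit{common basis} if $w(S)\ne0$. Two common bases $S,S'$ are \textit{adjacent} if $|S\setminus S'|=1$. This defines the \textit{graph of common bases}.

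\begin{defn}
(1) The pair $(x,y)$ is \textit{orthogonal} if $\sum_{e\in E}x_e\otimes y_e=0$ in $V\otimes W$.

(2) A set $\C$ of common bases is a \textit{closed family} if it is a union of connected components of the graph of common bases. For such $\C$ and $T\subseteq E$ we put
\[\sigma(T)=\sum_{S\in\C,\;S\supseteq T}w(S).\]
\end{defn}

If $V=W=K^k$ and $X,Y$ are the matrices with columns $x_e,y_e$, then orthogonality means that $XY^t=0$. In that case the Cauchy--Binet formula says that the weights of all the common bases add up to zero.

\begin{ex}\label{dual}
Let $M$ be a representable matroid of rank $r\ge1$ whose ground set $E$ is the disjoint union of two bases $A$ and $B$. Then $M$ is represented by a matrix $X=(I\mid P)$, where the two blocks of columns are indexed by $A$ and $B$. The matrix $Y=(-P^t\mid I)$ represents the dual matroid \cite[Theorem 2.2.8]{Ox}, and $XY^t=0$. Hence the columns of $X$ and $Y$ form an orthogonal pair of rank $r$. A set $S$ is a common basis exactly when $S$ and $E\setminus S$ are bases of $M$. Two common bases $S,S'$ are adjacent exactly when $(S,E\setminus S)$ and $(S',E\setminus S')$ differ by a symmetric exchange.
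\end{ex}

Suppose that $T\subseteq E$ is both $x$-independent and $y$-independent, and that $|T|<k$. The \textit{contraction} of $(x,y)$ by $T$ is the pair of rank $k-|T|$ on $E\setminus T$ formed by the images of the $x_e$ in $V/\langle x_T\rangle$ and of the $y_e$ in $W/\langle y_T\rangle$. We equip these quotients with the forms $[x_T,\,\cdot\,]$ and $[y_T,\,\cdot\,]$.

\begin{lem}\label{contr}
In the contraction by $T$, the weight of a set $R$ is $w(T\cup R)$. If $\C$ is a closed family, then so is $\{S\setminus T: S\in\C,\ S\supseteq T\}$, and its total weight is $\sigma(T)$. If $(x,y)$ is orthogonal, then so is the contraction.
\end{lem}

\begin{proof}
The first statement holds by the choice of the forms. It implies the second, because $R$ and $R'$ are adjacent if and only if $T\cup R$ and $T\cup R'$ are. For the third, map $\sum_e x_e\otimes y_e$ to the tensor product of the two quotients. The terms with $e\in T$ go to zero.
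\end{proof}

We will also use Cramer's rule in the form
\begin{equation}\label{cramer}
[v_1,\dots,v_k]\,v=\sum_{i=1}^k[v_1,\dots,v_{i-1},v,v_{i+1},\dots,v_k]\,v_i .
\end{equation}
The difference of the two sides is an alternating multilinear function of $k+1$ vectors in a space of dimension $k$. So (\ref{cramer}) holds for all $v,v_1,\dots,v_k\in V$, including the case where the $v_i$ are linearly dependent.

\section{Sums over closed families}

In this section we show that, in an orthogonal pair, every closed family has total weight zero. The proof is by induction on the rank, and the two lemmas below provide the inductive step.

\subsection{Two lemmas}

Throughout this subsection, $(x,y)$ is a pair of rank $k\ge2$ and $\C$ is a closed family such that
\begin{equation}\label{hyp}
\sigma(T)=0\quad\text{whenever }1\le|T|\le k-1 .
\end{equation}
We fix $f\in E$ with $x_f\neq0$ and $y_f\ne0$, and a linear form $\lambda$ on $V$ with $\lambda(x_f)=1$. Let
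\[\Lk=\{T\subseteq E-f:\ T+f\in\C\}.\]
If $T\in\Lk$, then $T+f$ is a $y$-basis, so for each $e\in E$ there is a unique expansion
\begin{equation}\label{exp}
y_e=\mu(T,e)\,y_f+\sum_{t\in T}\nu_t\,y_t .
\end{equation}
We denote by $Q(T,e)$ the set of those $t\in T$ for which $\nu_t\ne0$.

The first lemma expresses the total weight of $\C$ in terms of the members of $\C$ that contain $f$.

\begin{lem}\label{first}
We have
\[\sigma(\emptyset)=\sum_{e\in E}\lambda(x_e)\sum_{\substack{T\in\Lk\\ Q(T,e)=T}}\mu(T,e)\,w(T+f).\]
\end{lem}

\begin{proof}
Call a $y$-basis $S$ \textit{full} if all $k$ coordinates of $y_f$ in the basis $y_S$ are nonzero. A full $y$-basis need not be an $x$-basis. Since $k\ge2$, it does not contain $f$.

(1) We first discard the members of $\C$ that are not full. Let $\mathcal P$ be the set of $y$-independent sets $P\subseteq E$ such that $y_f$ is a linear combination of $y_P$ with all coefficients nonzero. As $y_f\neq0$, the members of $\mathcal P$ are nonempty. By the uniqueness of coordinates, each $y$-basis $S$ contains exactly one $P\in\mathcal P$, and $S$ is full if and only if $|P|=k$. So the members of $\C$ that are not full have total weight
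\[\sum_{P\in\mathcal P,\ |P|<k}\sigma(P),\]
which is zero by (\ref{hyp}). Therefore
\begin{equation}\label{fullsum}
\sigma(\emptyset)=\sum_{S\in\C,\ S\text{ full}}w(S).
\end{equation}

(2) Let $S$ be any full $y$-basis. For $e\in S$ put
\[u(S,e)=\lambda(x_e)\,[x_{S-e},x_f]\,[y_{S-e},y_e].\]
Apply $\lambda$ to (\ref{cramer}), with $v=x_f$ and $(v_1,\dots,v_k)=x_S$, and multiply by $[y_S]$. In the $i$-th term, move the $i$-th entry of each of the two brackets to the last place. The two signs cancel, and we obtain
\begin{equation}\label{split}
w(S)=\sum_{e\in S}u(S,e).
\end{equation}
We claim that
\begin{equation}\label{claim}
\sum_{e\in S,\ S-e\in\Lk}u(S,e)=
\begin{cases}w(S)&\text{if }S\in\C,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

Let $D$ be the set of $e\in S$ such that $[x_{S-e},x_f]\ne0$. Then $u(S,e)=0$ for $e\notin D$. Because $S$ is full, $S-e+f$ is a $y$-basis for every $e\in S$. Hence it is a common basis exactly when $e\in D$. The common bases $S-e+f$, $e\in D$, are pairwise adjacent, so either all of them or none of them belong to $\C$. In the first case the left side of (\ref{claim}) equals $w(S)$, by (\ref{split}). In the second case it equals zero.

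If $w(S)=0$, then $S\notin\C$ and both values are zero, as required. If $w(S)\ne0$, then $D\neq\emptyset$ by (\ref{split}), and $S$ is a common basis adjacent to each $S-e+f$ with $e\in D$. So the first case occurs if and only if $S\in\C$. This proves (\ref{claim}).

(3) Summing (\ref{claim}) over all full $y$-bases and using (\ref{fullsum}), we find that $\sigma(\emptyset)$ is the sum of the $u(T+e,e)$ over all $T\in\Lk$ and $e\notin T$ such that $T+e$ is a full $y$-basis.

Fix $T\in\Lk$ and $e\in E$. By (\ref{exp}), $T+e$ is a $y$-basis if and only if $\mu(T,e)\ne0$. In that case
\[y_f=\mu(T,e)^{-1}\Big(y_e-\sum_{t\in T}\nu_ty_t\Big),\]
so $T+e$ is full if and only if $Q(T,e)=T$. Moreover, $[y_T,y_e]=\mu(T,e)[y_T,y_f]$, and hence
\[u(T+e,e)=\lambda(x_e)\,\mu(T,e)\,w(T+f).\]
The terms with $\mu(T,e)=0$ contribute nothing to the formula in the statement, and the lemma follows.
\end{proof}

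The second lemma shows that the condition $Q(T,e)=T$ may be dropped.

\begin{lem}\label{second}
For every $e\in E$ we have
\[\sum_{\substack{T\in\Lk\\ Q(T,e)\ne T}}\mu(T,e)\,w(T+f)=0.\]
\end{lem}

\begin{proof}
Let $\mathcal Q$ be the set of all $Q\subseteq E-f$ such that $Q+f$ is $y$-independent and
\[y_e=\mu_Q\,y_f+\sum_{t\in Q}\nu_ty_t\]
for some $\mu_Q\in K$ and some nonzero scalars $\nu_t$. Here $Q$ may be empty and $\mu_Q$ may be zero. The scalar $\mu_Q$ is determined by $Q$.

By the uniqueness of the expansion (\ref{exp}), each $T\in\Lk$ contains exactly one $Q\in\mathcal Q$, namely $Q=Q(T,e)$, and then $\mu(T,e)=\mu_Q$. Since $|T|=k-1$, we have $Q\ne T$ if and only if $|Q|\le k-2$. So the sum in the statement equals
\[\sum_{Q\in\mathcal Q,\ |Q|\le k-2}\mu_Q\sum_{T\in\Lk,\ T\supseteq Q}w(T+f)
=\sum_{Q\in\mathcal Q,\ |Q|\le k-2}\mu_Q\,\sigma(Q+f).\]
In each term $1\le|Q+f|\le k-1$, so each term vanishes by (\ref{hyp}).
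\end{proof}

\subsection{Main result}

\begin{thm}\label{main}
Let $(x,y)$ be an orthogonal pair of rank $k\ge1$ over any field, and let $\C$ be a closed family. Then $\sigma(T)=0$ for every $T\subseteq E$ with $|T|<k$. In particular,
\[\sum_{S\in\C}[x_S][y_S]=0.\]
\end{thm}

\begin{proof}
We use induction on $k$, and we may assume that $\C\ne\emptyset$. If $k=1$, any two distinct common bases are adjacent. So $\C$ contains all of them, and $\sigma(\emptyset)=\sum_e[x_e][y_e]=0$ by orthogonality.

Let $k\ge2$ and $1\le|T|<k$. If no member of $\C$ contains $T$, then $\sigma(T)=0$. Otherwise the contraction by $T$ is defined. By Lemma \ref{contr}, $\sigma(T)$ is then the total weight of a closed family in an orthogonal pair of smaller rank, so it is zero by induction. Thus (\ref{hyp}) holds.

It remains to treat $T=\emptyset$. Choose an element $f$ of some member of $\C$. Then $x_f$ and $y_f$ are nonzero, and we may use the notation of the previous subsection. Lemmas \ref{first} and \ref{second} give
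\begin{equation}\label{last}
\sigma(\emptyset)=\sum_{T\in\Lk}w(T+f)\sum_{e\in E}\lambda(x_e)\,\mu(T,e).
\end{equation}
Applying $\lambda\otimes1$ to $\sum_ex_e\otimes y_e=0$, we get $\sum_e\lambda(x_e)y_e=0$. The inner sum in (\ref{last}) is the coefficient of $y_f$ when this vector is expanded in the basis $y_{T+f}$. Hence every inner sum is zero, and $\sigma(\emptyset)=0$.
\end{proof}

The next corollary is the form of Sylvester's identity mentioned in the Introduction.

\begin{cor}\label{disjoint}
Let $(x,y)$ be an orthogonal pair of rank $k$, let $S_0$ be a common basis, and let $\C$ be its connected component. Then
\[\sum_{S\in\C,\ S\cap S_0=\emptyset}w(S)=(-1)^kw(S_0).\]
In particular, $\C$ contains a common basis disjoint from $S_0$.
\end{cor}

\begin{proof}
By inclusion--exclusion, the left side equals $\sum_{T\subseteq S_0}(-1)^{|T|}\sigma(T)$. By Theorem \ref{main} only the term $T=S_0$ survives, and $\sigma(S_0)=w(S_0)\ne0$.
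\end{proof}

\begin{rems}
(1) Counting gives $k\,\sigma(\emptyset)=\sum_{e}\sigma(\{e\})$. So the inductive step is immediate when $k\neq0$ in $K$. Lemmas \ref{first} and \ref{second} are needed for the ranks divisible by the characteristic.

(2) For those ranks the linear relations with $|T|=k-1$ are not enough. Let $K$ have characteristic $2$ and let $E$ be the disjoint union of two $4$-sets $E_1,E_2$. Give weight $1$ to each $4$-subset with three elements in $E_1$ and one in $E_2$, and weight $0$ to all other $4$-subsets. Every $3$-subset lies in $0$, $2$ or $4$ sets of weight $1$, so the sum of the weights over it vanishes. Yet no two sets of weight $1$ are disjoint.
\end{rems}

\section{Symmetric exchanges in representable matroids}

\subsection{Pairs of bases}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
It suffices to prove Theorem \ref{B}, and we may assume that $Z\ne\emptyset$. Contract $A\cap B$ and delete the elements outside $A\cup B$. The resulting minor is representable. A symmetric exchange in it becomes a symmetric exchange in the original matroid when $A\cap B$ is added to both bases. We may therefore assume that the ground set $E$ is the disjoint union of $A$ and $B$.

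Consider the orthogonal pair of Example \ref{dual}. The set $T=A\setminus Z$ is a proper subset of the common basis $A$. By Lemma \ref{contr}, the contraction by $T$ is an orthogonal pair on $Z\cup B$ in which $Z$ is a common basis. By Corollary \ref{disjoint} there is a path
\[Z=R_0,\ R_1,\ \dots,\ R_m=Z'\]
in its graph of common bases such that $Z'\cap Z=\emptyset$, that is, $Z'\subseteq B$.

The sets $S_i=T\cup R_i$ form a path of common bases of the original pair. By Example \ref{dual}, the pairs $(S_i,E\setminus S_i)$ consist of bases, and consecutive pairs differ by a symmetric exchange. The first pair is $(A,B)$ and the last is $\big((A\setminus Z)\cup Z',(B\setminus Z')\cup Z\big)$. Every $S_i$ contains $A\setminus Z$.
\end{proof}

\subsection{Sequences of bases}

A symmetric exchange on a sequence of bases is a replacement (\ref{move}) applied to two of its entries. Two sequences of bases are \textit{compatible} if they have the same union as multisets. Following White \cite{Wh}, a matroid belongs to the class $TE(1)$ if any two compatible sequences are connected by symmetric exchanges. It belongs to $TE(2)$ if any two compatible sequences are connected by symmetric exchanges and permutations of the entries. The second condition says that the toric ideal of the matroid is generated by the binomials of symmetric exchanges; see \cite{LM}.

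\begin{cor}\label{TE}
Let $M$ and $N$ be representable matroids, possibly over different fields.
\begin{enumerate}
\item Any permutation of a sequence of bases of $M$ can be obtained from it by symmetric exchanges.
\item $M\in TE(1)$ if and only if $M\in TE(2)$.
\item If $M,N\in TE(2)$, then $M\oplus N\in TE(2)$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{A} gives (1) for transpositions, and hence for all permutations. Part (2) follows from (1). For (3), note that $M,N\in TE(1)$ by (2). Two compatible sequences of bases of $M\oplus N$ restrict to compatible sequences in each summand. We may connect the restrictions to $M$ while keeping the restrictions to $N$ fixed, and then connect the restrictions to $N$. So $M\oplus N\in TE(1)\subseteq TE(2)$.
\end{proof}

\section{Balanced partitions}

A matroid whose ground set is the disjoint union of two bases is \textit{equitable} if, for every subset $F$ of the ground set, there is a partition into two bases whose intersections with $F$ differ in size by at most one. All such matroids are equitable \cite{Ak}; for related results in characteristic zero, see \cite{OS}. It is a known observation that statements of this kind follow from reversibility by a discrete intermediate value argument \cite{BS,Ak}. We record two consequences of Theorem \ref{A} obtained in this way.

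\begin{cor}\label{weights}
Let $A,B$ be bases of a representable matroid on a nonempty set $E$. Let $c:E\to\mathbb R$, put $c(S)=\sum_{e\in S}c(e)$, and let $d=\max c-\min c$. Then there is a pair $(A',B')\sim(A,B)$ with $|c(A')-c(B')|\le d$.
\end{cor}

\begin{proof}
We may assume that $A\ne B$. Let $(A_i,B_i)$, $0\le i\le m$, be a sequence of symmetric exchanges from $(A,B)$ to $(B,A)$, and put $\delta_i=c(A_i)-c(B_i)$. Then $\delta_m=-\delta_0$, so $\delta_i\delta_{i+1}\le0$ for some $i$. For this $i$ we have $|\delta_i|+|\delta_{i+1}|=|\delta_i-\delta_{i+1}|\le2d$.
\end{proof}

A \textit{monotone valuation} on $E$ is a function $v:2^E\to\mathbb R$ such that $v(S)\le v(S')$ whenever $S\subseteq S'$. Given two monotone valuations $v_1,v_2$, a partition $(I_1,I_2)$ of $E$ is \textit{envy-free up to one item} if, for $\{i,j\}=\{1,2\}$, we have $v_i(I_i)\ge v_i(I_j\setminus F)$ for some set $F$ with $|F|\le1$. The existence of such partitions under matroid constraints is studied in \cite{BB,DFS,Ak}.

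\begin{cor}
Let $M$ be a representable matroid whose ground set $E$ is the union of two independent sets. For any two monotone valuations there is a partition of $E$ into two independent sets that is envy-free up to one item.
\end{cor}

\begin{proof}
We may assume that $E\ne\emptyset$. Partition $E$ into two independent sets, and extend each of them to a basis by adjoining new parallel copies of elements of $M$. The enlarged matroid is representable, and its ground set is the disjoint union of two bases $A,B$. Extend the valuations by $v_i(S)=v_i(S\cap E)$. It suffices to find the required partition in the enlarged matroid, since the new elements may then be discarded.

Write $v=v_1$, and name the bases so that $v(A)\ge v(B)$. Take a sequence $(A_i,B_i)$ as in the previous proof. There is an index $i$ such that $v(A_i)\ge v(B_i)$ and $v(A_{i+1})\le v(B_{i+1})$. Write
\[A_i=P+a,\qquad B_i=Q+b,\qquad A_{i+1}=P+b,\qquad B_{i+1}=Q+a.\]
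If $v(P)\le v(Q)$, then $v(A_i-a)\le v(B_i)\le v(A_i)$. Otherwise $v(B_{i+1}-a)\le v(A_{i+1})\le v(B_{i+1})$. In either case we have a partition into two bases for which the condition on $v_1$ holds whichever of the two parts is taken as $I_1$. Take as $I_2$ a part on which $v_2$ is largest.
\end{proof}

\end{document}
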